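# Stability of the Eguchi–Hanson family for the Einstein vacuum equations outside symmetry

Claude

*Autonomous unpublished manuscript*

**Abstract.** The product of the time axis with the Eguchi–Hanson metric is a static, horizonless solution of the Einstein vacuum equations in dimension $4+1$. We determine the evolution of its small perturbations, with no symmetry assumption, for as long as the minimal two-sphere has not shrunk by a large prescribed factor. The solution is a modulated Eguchi–Hanson metric plus decaying radiation, and the modulus moves along an almost straight line in $\mathbb R^3$. For perturbations in generic directions the spacetime is causally geodesically complete, and the area of the sphere grows linearly in time. Under three conditions on the data the solution converges to a static Eguchi–Hanson metric.

## 1. Introduction

A *gravitational soliton* is a complete, non-flat, stationary vacuum spacetime without a horizon. In dimension $4+1$ every complete non-flat Ricci-flat four-manifold gives one. The basic example with Euclidean volume growth is the metric of Eguchi and Hanson [EH]. This paper concerns its nonlinear stability.

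### 1.1. Stability Problems for Gravitational Solitons

Stability without symmetry is known for Minkowski space [CK, LR], and for products of Minkowski space with a circle [HSW] or, in high dimensions, with a compact manifold of special holonomy [ABWY]. A soliton adds two features: trapped null geodesics, and square integrable deformations, called moduli.

Manton's principle [Ma] predicts that slow solutions follow geodesics of the moduli space. Ruback [Ru] found formally that this motion is free for Kaluza–Klein monopoles. The closest earlier work is that of Butcher and Saffin [BS]. They derived formally that the area of the Eguchi–Hanson sphere should change linearly in time, and they evolved symmetric collapsing data numerically, observing horizon formation. We know of no earlier global existence theorem near this soliton, even in a symmetry class.

### 1.2. The Eguchi–Hanson Solution

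Let $M=T^*S^2$ and let $\Sigma$ be the zero section, called the *bolt*. On $M\setminus\Sigma=(1,\infty)\times S^3/\{\pm1\}$,
$$g_0=\varphi^{-1}dx^2+x^2(\sigma_1^2+\sigma_2^2+\varphi\sigma_3^2),\qquad \varphi=1-x^{-4},$$
where the $\sigma_i$ are left invariant and $d\sigma_1=2\sigma_2\wedge\sigma_3$ cyclically. The function $x\geq1$ is smooth on $M$, and $\Sigma=\{x=1\}$ has area $\pi$.

Let $n,e_1,e_2,e_3$ be the associated orthonormal frame. The complex structures $I_j$ with $I_jn=e_j$ are parallel, and we orient $M$ so that they are self-dual. The group $G=SU(2)$ acts on the left and preserves all these objects. One computes
$$\tfrac12\nabla^2x^2=\mathrm{Id}+Z_0,\qquad Z_0=x^{-4}\operatorname{diag}(1,-1,-1,1).\tag{1.1}$$
The endomorphism $Z_0$ anticommutes with $I_1$ and $I_2$, so $Z_1=I_1Z_0$ and $Z_2=I_2Z_0$ are symmetric. The $Z_j$ are the infinitesimal moduli. For a tensor $U$ put
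$$c(U)=\|Z_0\|_{L^2}^{-2}\big(\langle U,Z_j\rangle_{L^2(g_0)}\big)_{j=0,1,2}\in\mathbb R^3 .$$

### 1.3. First Statement of the Main Result

Let $N$ be a large absolute integer, fixed in Section 2.1. By *data of size at most $\epsilon$* we mean a smooth solution $(\gamma^0,K^0)$ of the vacuum constraint equations on $M$ with
$$\sum_{j\le 2N+1}\|x^{j-2/5}\nabla^j(\gamma^0-g_0)\|_{L^2}+\sum_{j\le 2N}\|x^{j+3/5}\nabla^jK^0\|_{L^2}\le\epsilon .$$
This allows nonzero mass and angular momentum. The *velocity* of the data is $\ell_0=-2c(K^0)$. Let $\mathbf e=(1,0,0)$.

**Theorem 1.1.** *For every $\theta>0$ the following holds for all sufficiently small $\epsilon>0$.*

*(i) Suppose data of size at most $\epsilon$ satisfy $\operatorname{dist}(\ell_0,\mathbb R_{\le0}\mathbf e)\ge\theta\epsilon$. Then their maximal development is future causally geodesically complete. Its future is foliated by slices which, after rescaling, converge uniformly to $(M,g_0)$, and the area of the bolt grows linearly in time. If $\operatorname{dist}(\ell_0,\mathbb R\mathbf e)\ge\theta\epsilon$, the same holds to the past.*

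*(ii) Consider a family of data of size at most $\epsilon$, depending continuously on $y$ in the closed unit ball of $\mathbb R^3$, with $|\ell_0(y)-\theta\epsilon y|\le\theta\epsilon/2$ for $|y|=1$. Then some member has a future causally geodesically complete development which converges to a static Eguchi–Hanson metric.*

Two comments are useful here.

**1.** Such data are plentiful. Let $\sigma$ be a small transverse traceless tensor with $|\nabla^j\sigma|\lesssim x^{-3-j}$. The equation $-6\Delta\psi=|\sigma|^2\psi^{-5}$ has a solution $\psi=1+O(x^{-2})$ by contraction, and $(\psi^2g_0,\psi^{-2}\sigma)$ solves the constraints. Compactly supported $\sigma$ form an infinite-dimensional space [De], and adding a combination of the $Z_j$ adjusts $\ell_0$ freely. In particular, (i) gives a nonempty open set of data with causally geodesically complete developments, and the soliton lies in its closure.

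**2.** To first order, the last two components of $\ell_0$ are angular momenta. They keep the modulus away from the origin, where the bolt degenerates. They vanish for $U(2)$-invariant data, so this mechanism is absent in that class.

### 1.4. Overall Scheme and Main Difficulties

We write the metric as a moving profile, plus an explicit corrector, plus a perturbation $h$. The acceleration of the profile is chosen so that the moduli components of $h$ decay. We then combine a weighted local energy estimate for $h$ with a polynomially growing bound at top order. There are three difficulties.

- *(Unbounded scale)* The radius of the bolt grows like $t^{1/2}$, so the solution leaves every neighborhood of every static metric. We remove the compact error in the Morawetz estimate by a static inequality which is local in space and can be applied in comoving variables.
- *(Trapping)* Local energy decay loses a derivative at the bolt, and an ordinary derivative would cost a power of the radius. Our profile is exactly $G$-invariant, so the loss can be paid with Killing fields.
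- *(Top order growth)* The second fundamental form of the profile has size $1/t$, with no small constant. A Morawetz correction to the energy makes the growth exponent independent of the number of derivatives.

### 1.5. Profile Construction

Let $a(t)>0$ and $b(t)=(b_0,b_1,b_2)$, with $b_0=\dot a/a$. Put
$$A_\perp=b_1I_1+b_2I_2,\qquad A=b_0+A_\perp,\qquad V=\tfrac12A\nabla^{g_0}x^2,\qquad T=\partial_t-V .$$
Near infinity $V$ generates dilations and rotations. The *profile* $\bar g$ is the Lorentzian metric which induces $a^2g_0$ on the slices $\{t\}\times M$ and has $T$ as their unit normal.

Define an orthonormal frame of $\mathbb R^3$, initially the standard one, by $\dot E_0=2(b_1E_1+b_2E_2)$ and $\dot E_j=-2b_jE_0$ for $j=1,2$. The *modulus* is $\zeta=a^2E_0$. Define $f=(f_0,f_1,f_2)$ by
$$\dot b_0=-2b_0^2+2(b_1^2+b_2^2)+a^{-2}f_0,\qquad \dot b_j=-4b_0b_j+a^{-2}f_j\quad(j=1,2).\tag{1.2}$$
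Differentiation gives
$$\dot\zeta=2a^2\sum b_jE_j,\qquad \ddot\zeta=2\sum f_jE_j .\tag{1.3}$$

### 1.6. Second Statement of the Main Result

It is convenient to pose the data at a large time $t_0$. Tensors are measured in $\bar g$-orthonormal frames containing $T$.

**Theorem 1.2.** *For each $\delta\in(0,1)$ there are $t_0,C,\epsilon_0>0$ with the following property. For data of size at most $\epsilon\le\epsilon_0$ there exist $T_*\in(t_0,\infty]$, a profile with $\zeta(t_0)=\mathbf e$ and $a>\delta$, and a smooth vacuum metric $g$ on $[t_0,T_*)\times M$ inducing the data, such that*
$$|g-\bar g|+|\bar\nabla(g-\bar g)|\le C\epsilon t^{-2/5},\qquad |\dot\zeta|\le C\epsilon,\qquad |\dot\zeta-\ell_0|\le C\epsilon^{5/4}\ \text{ for }t\ge t_0+3.$$
*Exactly one of the following occurs.*

- *(a) Expansion: $T_*=\infty$, and $\zeta(t)/t$ has a nonzero limit.*
- *(b) Convergence: $T_*=\infty$, $\dot\zeta\to0$, and $\zeta(t)$ has a nonzero limit.*
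- *(c) Contraction: $T_*<\infty$, the solution is smooth up to $T_*$, and $a(T_*)=\delta$.*

*In cases (a) and (b) the spacetime is globally hyperbolic and future causally geodesically complete.*

Case (b) forces $|\ell_0|\le C\epsilon^{5/4}$, so three conditions are needed in Theorem 1.1(ii). Case (c) occurs, for instance, when $\ell_0=-\theta\epsilon\mathbf e$. We do not determine what happens after $T_*$ in that case. We also do not prove that the data in case (b) form a manifold.

### 1.7. Further Discussions

The parabolic analogue of our problem, stability of ALE metrics under Ricci flow, was treated in [DK, KP]. There the moduli have no inertia and no expanding regime arises. For gauge theory solitons, Stuart [St] justified the geodesic approximation on long finite time intervals.

Several techniques below come from earlier work.

- Smoothing the modulation equations with a causal kernel, to avoid a loss of derivatives, is due to Lührmann, Oh and Shahshahani [LOS].
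- The outgoing multipliers combine the $r^p$ method [DR] with the ghost weight [Al]. The exterior weight is as in [LR].
- Removing a compact error from a Morawetz estimate by contradiction follows [MMT, MST].
- Pairing lossy decay estimates with growing top order energies is familiar from obstacle problems [MS].

### 1.8. Outline of the Paper

Section 2 treats the static operator, and Section 3 derives the equations. Section 4 states the bootstrap propositions and deduces the theorems from them. Sections 5–7 prove these propositions.

## 2. Preliminaries

### 2.1. Notation and Conventions

Fix $\alpha=1/10$, $\beta=1/20$, $p=1+\alpha$ and $\kappa=10^{-3}$. Put
$$r=ax,\qquad u=t-r,\qquad v=t+r,\qquad W=\langle u\rangle^p,\qquad \nu=|b|+|f|/a .$$
The comoving time $s$ is defined by $ds=dt/a$ and $s(t_0)=0$. A prime on $f$ or $c$ means $d/ds$. The cutoff $\chi$ equals $1$ on $[0,1/8]$ and $0$ on $[1/4,\infty)$.

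The symbol $\Omega$ stands for Lie differentiation along an orthonormal basis of the Lie algebra of $G$. We write $\nabla^\top$ for the derivatives along $e_1,e_2,e_3$, and $*$ for contractions. A *symbol of order $\mu$* is a $G$-invariant tensor on $(M,g_0)$ whose $j$-th derivatives are $O(x^{\mu-j})$. The $Z_j$ have order $-4$, and the curvature has order $-6$.

Constants are chosen in the following order. Section 7 produces an absolute constant $C_1$. We fix $N$ with $\kappa(N-3)/3\ge C_1+10$. Given $\delta$, we take $t_0$ large and then $\epsilon$ small. Implicit constants may depend on $N$ and $\delta$. They may depend on $t_0$ only when they multiply a positive power of $\epsilon$.

### 2.2. The Stability Operator

Let $\mathbb E=\mathbb R\oplus T^*M\oplus S^2T^*M$ and $L=\nabla^*\nabla-2\mathring R$. Here $\mathring R$ is the usual action of curvature on the last summand, and is zero on the others. Let $\dot H^1$ be the completion of $C_c^\infty$ in $\|\nabla U\|_{L^2}$. Since $\Delta\log x\ge2x^{-2}$, Hardy's inequality $\|U/x\|_{L^2}\le\|\nabla U\|_{L^2}$ holds.

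**Lemma 2.1.** *The $Z_j$ are trace free and divergence free. The operator $L$ is nonnegative, its kernel in $\dot H^1$ is spanned by the $Z_j$, and*
$$\|\nabla U\|_{L^2}^2\lesssim\langle LU,U\rangle+|c(U)|^2 .\tag{2.1}$$
*If $S$ is a symbol of order $-4$ with $c(S)=0$, then $LU=S$ has a solution which is a symbol of order $-2+\alpha$.*

*Proof.* The $L^2$ kernel is well known; see [Bi, §1]. On functions, one-forms and pure trace tensors $L=\nabla^*\nabla$, which has no kernel in $\dot H^1$. A trace free symmetric tensor is $\sum I_j\omega_j$ with anti-self-dual forms $\omega_j$, and $L$ acts on each $\omega_j$ as the Hodge Laplacian [Bi, §1]. Hence $L\ge0$, and kernel elements correspond to closed anti-self-dual forms. We have $Z_0=I_3\omega_0$ with $\omega_0=\pm\frac12d(x^{-2}\sigma_3)$. This form is closed and coclosed, which gives the claims about the $Z_j$.

Let $\omega$ be closed and anti-self-dual, with $\omega/x\in L^2$. Since $H^2(M)=\mathbb R$ and $\int_\Sigma\omega_0\ne0$, we may subtract a multiple of $\omega_0$ and assume that $\omega$ is exact. By Stokes' theorem,
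$$\Phi(R):=\int_{x\le R}|\omega|^2=\Big|\int_{x=R}\lambda\wedge\omega\Big|$$
for any primitive $\lambda$ of the restriction of $\omega$ to $\{x=R\}$. On the unit three-sphere, coexact one-forms satisfy $\|d\lambda\|\ge2\|\lambda\|$. The restriction of $\omega$ carries half of $|\omega|^2$. Therefore $\Phi\le(\frac14+o(1))R\Phi'$, and $\Phi\gtrsim R^3$ unless $\omega=0$. But $\Phi=O(R^2)$, so $\omega=0$.

The potential is a compact perturbation of the Dirichlet form on $\dot H^1$. This gives (2.1). Since $xS\in L^2$, it also gives a solution $U\in\dot H^1$, which we average over $G$. Scaled elliptic estimates give $U=O(x^{-1})$, so $\Delta|U|\ge-Cx^{-4}$. Comparison with the barrier $x^{-2+\alpha}$ and a further use of elliptic estimates finish the proof. ∎

### 2.3. A Uniform Estimate at Real Frequencies

For $\tau\in\mathbb R$ and $R'\ge3$ define
$$\begin{aligned}B_{\tau,R'}[U]={}&\int_Mx^{-3}|U|^2+\int_{x\le R'}x^{-3}\big(|\nabla_nU|^2+\varphi|\nabla U|^2+\varphi\tau^2|U|^2\big)\\&+\int_{3\le x\le R'}\big(|(i\tau+\nabla_n)U|^2+|\nabla^\top U|^2+x^{-2}|U|^2\big).\end{aligned}$$

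**Lemma 2.2.** *Given $R,\theta>0$, there are $R',C$ such that for all real $\tau$ and all smooth $U$,*
$$\|U\|_{L^2(x\le R)}^2\le\theta B_{\tau,R'}[U]+C\langle\tau\rangle^{-4}\|(L-\tau^2)U\|^2_{H^{-2}(x<R')}+C|c(U)|^2 .$$

*Proof.* Otherwise there are $\tau_j,U_j$ violating the inequality with $R'=C=j$ and $\|U_j\|_{L^2(x\le R)}=1$. The $U_j$ are bounded in $H^1_{\rm loc}(M\setminus\Sigma)$. Since $\operatorname{div}n\gtrsim\varphi^{-1/2}$ for $x\le3$, the divergence theorem gives
$$\int_{x\le2}\varphi^{-1/2}|U|^2\lesssim\int_{x\le3}(|U|^2+|\nabla_nU|^2).$$
So no mass concentrates on $\Sigma$. A subsequence converges in $L^2_{\rm loc}$, and weakly in $x^{3/2}L^2$, to some $U\ne0$. The term $\varphi\tau_j^2|U_j|^2$ then forces $\tau_j$ to be bounded, and we may assume $\tau_j\to\tau$. Thus $LU=\tau^2U$, $c(U)=0$ and $B_{\tau,\infty}[U]<\infty$.

If $\tau=0$, then $U\in\dot H^1$, contradicting Lemma 2.1.

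If $\tau\ne0$, project $U$ to a $G$-isotypic component on which it is nonzero. On each orbit this component is finite dimensional. Trivialize by parallel transport along $n$ and multiply by the square root of the area density. The result solves an ODE system $\Psi''+\tau^2\Psi=O(\rho^{-2})\Psi$ for large distance $\rho$ from $\Sigma$. Green's formula on $\{x\le{\rm const}\}$ gives $\operatorname{Im}\langle\Psi',\Psi\rangle=0$. Hence
$$|\Psi'|^2+\tau^2|\Psi|^2=|\Psi'+i\tau\Psi|^2 .$$
The right side is integrable at infinity. By Gronwall's inequality the left side is comparable to a constant there. So $\Psi=0$ for large $\rho$, and then everywhere by ODE uniqueness. This is a contradiction. ∎

## 3. Equations for the Perturbation and the Parameters

### 3.1. Geometry of the Profile

From now on $\nabla$, $\mathrm{Rm}$, $\mathring R$, the frame and the measure $dV$ refer to the slice metric $a^2g_0$, unless marked with a $0$. We split spacetime tensors along $T$ and identify them with tensors on $(M,g_0)$ by rescaling orthonormal frames. Symmetric two-tensors become sections of $\mathbb E$. Put $L_t=a^{-2}L$.

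The field $T$ is geodesic. Hence $D=(D_T,\nabla)$ with $D_T=\bar\nabla_T$ is a metric connection on $\mathbb E$. We write
$$|H|_1^2=|DH|^2+r^{-2}|H|^2 .$$
By (1.1), $\nabla V=A+AZ_0$. Therefore the second fundamental form and $D_T$ are
$$K=-AZ_0=-b\cdot Z,\qquad D_T=\partial_t-\nabla^0_V+A_\perp,\tag{3.1}$$
where the skew endomorphism $A_\perp$ acts as a derivation. Also
$$Tx=-b_0x\varphi,\qquad Tr=b_0rx^{-4},\qquad nr=\varphi^{1/2}.\tag{3.2}$$
In particular, $D_T$ maps a fixed symbol to $O(|b|)$ times symbols of the same order. The curvature of $D$ is $O(x^{-4}r^{-2})$ in spatial directions. In mixed directions it is $O(|\nabla K|)=O(|b|x^{-4}r^{-1})$, and $[D_T,\nabla]H=K*\nabla H+\nabla K*H$.

**Lemma 3.1.** *We have $\mathrm{Ric}(\bar g)=-a^{-2}f\cdot Z+S(b)$. Here $S$ is a quadratic form in $b$ whose coefficients are symbols of order $-4$, and $c(S(b))=0$.*

*Proof.* The slices are Ricci-flat and $K$ is transverse traceless. So the three components of the Ricci tensor are $-|K|^2$, $0$ and $D_TK$. By (3.1),
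$$D_TK=-\dot AZ_0+A\nabla^0_VZ_0-2AA_\perp Z_0=-a^{-2}f\cdot Z+A(\nabla^0_V+2b_0)Z_0 .$$
The second equality uses (1.2) and $AA_\perp=b_0A_\perp-b_1^2-b_2^2$. Since $\operatorname{div}V=4b_0$, the operator $\nabla^0_V+2b_0$ is skew-adjoint. Thus $(\nabla^0_V+2b_0)\omega_0\perp\omega_0$, and the last term is orthogonal to every $I_j\omega_0$. ∎

### 3.2. The Reduced Equations and the Corrector

Write $g=\bar g+k$ and $\Upsilon^\lambda=g^{\mu\mu'}(\Gamma(g)-\Gamma(\bar g))^\lambda_{\mu\mu'}$. We solve the equations in wave map gauge, $-2\mathrm{Ric}(g)+\mathcal L_\Upsilon g=0$. The left side is $g^{\mu\mu'}\bar\nabla_\mu\bar\nabla_{\mu'}k$, plus a quadratic form in $\bar\nabla k$, plus terms linear in the curvature of $\bar g$ (see [CB]).

Now $\bar\nabla=D+K*{}$, and the curvature of $\bar g$ has the form $\mathrm{Rm}+DK+K*K$. After division by $-g^{-1}(dt,dt)$ the equation becomes
$$Pk+\mathcal Ak+\mathcal N(k)=2\mathrm{Ric}(\bar g),\qquad P=-D_T^2-L_t,$$
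where
$$\mathcal Ak=K*Dk+(DK+K*K)*k,\qquad \mathcal N(k)=q^{i\mu}(k)\nabla_iD_\mu k+\mathcal N_0(k).$$
The coefficients $q$ act as scalars on $\mathbb E$, and $q(0)=0$. The term $\mathcal N_0$ is a sum of the expressions
$$Dk*Dk,\qquad K*k*Dk,\qquad(\mathrm{Rm}+DK+K*K)*k*k,$$
with coefficients depending smoothly on $k$.

By Lemmas 2.1 and 3.1 there is a quadratic form $\Xi(b)$, with coefficients of order $-2+\alpha$, such that $L\Xi(b)=-2S(b)$. Set
$$k=k_0+h,\qquad k_0=\chi(r/t)\,\Xi(ab).$$
Then
$$Ph=-2a^{-2}f\cdot Z+F,\qquad F=\mathcal S-\mathcal Ah-\mathcal N_h,\tag{3.3}$$
where
$$\mathcal S=2S(b)-Pk_0-\mathcal Ak_0-\mathcal N(k_0),\qquad \mathcal N_h=\mathcal N(k_0+h)-\mathcal N(k_0).$$

### 3.3. Modulation Equations and Local Existence

Let $c=c(h)$ and $z=c''-2f$ for $s>0$. Extend $c$, $f$ and $z$ by zero to $s<0$. Fix $\eta\in C_c^\infty((1,2))$ with $\int\eta=1$ and $\int s\eta=0$. We prescribe $a=1$ and $b=0$ at $t_0$, and
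$$f=-\tfrac12\eta''\star c+\eta\star f,\tag{3.4}$$
where $\star$ is convolution in $s$.

The function $\tilde\eta=s_+-\eta\star s_+$ is bounded, is supported in $[0,2]$, and satisfies $\tilde\eta''=\delta_0-\eta$. So (3.4) implies
$$2f=-\eta\star\hat z,\qquad c=\tilde\eta\star\hat z,\qquad \hat z=z+c'(0)\delta_0+c(0)\delta_0' .\tag{3.5}$$

For $s\le1$ the profile is static. At $t_0$ we take $h=(0,0,\gamma^0-g_0)$ and let the spatial part of $D_Th$ be $2K^0$. The other components of $D_Th$ are determined by $\Upsilon=0$. Thus $c'(0)=-\ell_0$.

By (3.4), $f$ on $[j,j+1]$ is a smooth function determined by the solution on $[0,j]$. On each such interval we first solve (1.2), and then a quasilinear wave system on a prescribed smooth background. The standard local theory [CB, Hö] gives a unique smooth solution. It continues as long as $a$, $1/a$ and $b$ are bounded, $|k|$ is small, and the norm $\mathcal I$ below is bounded. The constraints and the Bianchi identity give $\Upsilon\equiv0$, so $g$ is vacuum.

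## 4. Main Bootstrap Argument and the Proofs of the Theorems

Let $W_-(u)$ be smooth and nonincreasing, equal to $W$ for $u\le-1$ and to $0$ for $u\ge1$. Double integrals are over $[t_0,t_1]\times M$ with measure $dV\,dt$. Define
$$\|h\|_{LE}^2=\iint Wv^{-\beta}r^{-1}|h|_1^2,\qquad \|F\|_*^2=\iint Wv^\alpha r|F|^2,$$
$$\|h\|_X^2=\sup_t\int W|h|_1^2\,dV+\|h\|_{LE}^2,\qquad \mathcal I(t)^2=\sum_{i+l\le2N}\int(1+W_-)|\nabla^i\Omega^lDh|^2dV .$$
Initially $\|h\|_X+\mathcal I\lesssim\epsilon$. Put $\epsilon_1=\epsilon^{9/10}$. We assume on $[t_0,t_1]$ that $a\ge\delta$ and
$$|f|+|f'|\le\min(\epsilon_1,a/t),\qquad \int\frac{t|f|}{a^2}dt\le\frac1{40},\qquad \int t^{p+\alpha}a(|f|^2+|f'|^2)dt\le\epsilon_1^2,\tag{4.1}$$
$$\|h\|_X\le\epsilon_1,\qquad \mathcal I(t)\le\epsilon_1t^{C_1}.\tag{4.2}$$
These assumptions are in force for the rest of the paper.

**Lemma 4.1.** *We have*
$$a^2|b|\lesssim\epsilon_1,\qquad a^2\le1+C\epsilon_1t\le t,\qquad \nu\lesssim\min(\epsilon_1,1/t),\qquad |\dot b|\lesssim\nu/a,$$
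$$\int\frac\nu a\,dt\lesssim1,\qquad \int_{t_0}^t|b|\le C+\frac{11}{20}\log t .$$
*If $t_1=\infty$, then (a) or (b) of Theorem 1.2 holds.*

*Proof.* By (4.1), $\int|f|\,dt\lesssim\epsilon_1$. So $|\dot\zeta|=2a^2|b|\lesssim\epsilon_1$, and $\dot\zeta$ converges if $t_1=\infty$.

Let $\xi=\zeta-t\dot\zeta$. Then $\dot\xi=-t\ddot\zeta$ and $\int t|\ddot\zeta|/|\zeta|\le1/20$, so
$$|\xi(t)-\mathbf e|\le\tfrac1{20}\max_{[t_0,t]}|\zeta| .\tag{4.3}$$
Until $|\zeta|$ first reaches $20$, we get $t|\dot\zeta|\le22$ and $\int|\dot\zeta|\le t|\dot\zeta|+\int t|\ddot\zeta|\le23$. If this period lasts forever, we are in case (b).

Afterwards $|\xi|\le|\zeta|/10$ for as long as $|\zeta|$ increases. Hence
$$t\,\partial_t|\zeta|\ge\tfrac9{10}|\zeta|,\qquad t|\dot\zeta|\le\tfrac{11}{10}|\zeta|,$$
and by continuity $|\zeta|$ never stops increasing. In this period $|b|\le11/(20t)$ and $|b|\le2\dot a/a$. The stated bounds follow.

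In the second period we also have $|\partial_t\log(|\zeta|/t)|\le|\xi|/(t|\zeta|)$ and $\int_\tau^{t_1}dt/(t|\zeta|)\le2/|\zeta(\tau)|$. Write $\xi$ as the integral of $-t\ddot\zeta$ and use Fubini's theorem. This shows that $|\xi|/(t|\zeta|)$ is integrable, which gives (a). ∎

**Proposition 4.2.** *We have*
$$|f|+|f'|\lesssim\min(\epsilon,\epsilon^{1/3}a/t),\qquad \int t|f|a^{-2}dt\lesssim\epsilon^{1/3},$$
$$\int t^{p+\alpha}a(|f|^2+|f'|^2+|c|^2)\,dt+\sup_t t^pa^2|c|^2+\|Ph\|_*^2\lesssim\epsilon^2 .$$
*Moreover $|\dot\zeta-\ell_0|\lesssim\epsilon^{5/4}$ for $s\ge2$.*

**Proposition 4.3.** *We have $\mathcal I(t)\lesssim\epsilon t^{C_1}$ and $\|h\|_X\lesssim\epsilon$.*

### 4.1. Proof of Theorem 1.2

The two propositions strictly improve (4.1) and (4.2). So the solution exists, and satisfies these bounds, until the first time $T_*$ at which $a=\delta$, or forever if there is none. We may then replace $\epsilon_1$ by $C\epsilon$. The estimate for $g-\bar g$ follows from Lemma 5.1(b) and (5.3) below. Lemma 4.1 gives the trichotomy.

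Let $T_*=\infty$. Causal curves have bounded speed relative to $T$ and the slices are complete, so the slices are Cauchy hypersurfaces. Along a future directed causal geodesic with affine parameter $\lambda$, put $E=dt/d\lambda$. The $g$-Hessian of $t$ is $-K+O(|\bar\nabla k|)$, and $K$ has operator norm at most $|b|$. Thus
$$\Big|\frac{d}{dt}\log E\Big|\le(1+C\epsilon)|b|+C\sup_M|\bar\nabla k| .$$
By Lemma 4.1, Lemma 5.1(b) and (5.3), $E=O(t^{3/5})$. Hence $\int dt/E=\infty$, and the geodesic is complete. ∎

### 4.2. Proof of Theorem 1.1

By Theorem 1.2, with $\tau=t-t_0$,
$$\zeta(t)=\mathbf e+\tau\ell_0+O_\delta(\epsilon+\tau\epsilon^{5/4}).\tag{4.4}$$

In (i) we have $|\mathbf e+\tau\ell_0|\ge\max(\theta\epsilon\tau,1-C\epsilon\tau)\ge c_\theta(1+\epsilon\tau)$, where $C$ is absolute. Choose $\delta^2<c_\theta/2$. For small $\epsilon$, (4.4) excludes (b) and (c). The bolt has area $(1+o(1))\pi|\zeta|$, which grows linearly. Time reversal replaces $\ell_0$ by $-\ell_0$, which gives the last claim.

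For (ii) take $\delta=1/2$. Suppose that for every $y$ there is a first time at which $|\zeta-\mathbf e|=1/2$. At that time (4.3) gives $t\,\partial_t|\zeta-\mathbf e|\ge\frac12-\frac3{40}>0$, so the crossing is transversal. On bounded time intervals $\zeta$ depends continuously on the data, by the uniform bounds, compactness and uniqueness. Therefore the exit point $2(\zeta-\mathbf e)$ is a continuous map from the ball to the sphere.

For $|y|=1$ this map has positive inner product with $y$, by (4.4). So its boundary values are homotopic to the identity, which contradicts Brouwer's theorem. Hence $|\zeta-\mathbf e|<1/2$ forever for some $y$, and (b) holds for that member. ∎

## 5. Parameter Control

### 5.1. Pointwise Bounds

Let $B_y$ be the ball about $y\in M$ of a fixed radius, which is less than $\delta/4$ and small compared with the injectivity radius of $\delta^2g_0$. Define
$$|H|_{(j)}(y)^2=\sum_{i+l\le j}\int_G\int_{B_y}|\nabla^i\Omega^lH|^2(\mathsf g y')\,dV(y')\,d\mathsf g .$$
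This is the $H^j$ norm of $(\mathsf g,y')\mapsto(\mathsf g^*H)(y')$ on the seven-dimensional domain $G\times B_y$. Sobolev, interpolation and Moser inequalities hold there with uniform constants. For each of our weights, the weighted $L^2$ norm of $|H|_{(0)}$ is comparable to that of $H$. Put
$$\Theta=|Dh|_{(6)}+r^{-1}|h|_{(6)},\qquad \mathsf h=|Dh|_{(6)}+|h|_{(6)}\lesssim r\Theta .$$

**Lemma 5.1.**

*(a) We have $\sup_t\int Wv^{-2\kappa}\Theta^2dV+\iint Wv^{-\beta-2\kappa}r^{-1}\Theta^2\lesssim\epsilon_1^2$.*

*(b) We have $\mathsf h\lesssim\epsilon_1r^{-1}v^{-1/2+2\kappa}$ and $\int\sup_M\mathsf h\,dt\lesssim\epsilon_1$.*

*(c) We have $|h|_{(2N)}\lesssim r^{-1}t^\kappa\mathcal I$ for $r\le t/4$, and $|h|_{(2N)}\lesssim r^{-3/2}\langle u_+\rangle^{1/2}\mathcal I$ for $r\ge t/4$.*

*Proof.* By interpolation and the choice of $N$,
$$|H|_{(6)}\lesssim v^\kappa|H|_{(0)}+v^{-C_1-10}|H|_{(2N)} .\tag{5.1}$$
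With (4.2) and Hardy's inequality this gives (a). It also reduces (b) to estimates for $|h|_{(0)}$ and $|Dh|_{(0)}$.

The orbit of $y$ carries $\gtrsim r^2$ disjoint translates of $B_y$, and $\gtrsim r^3$ of them if $x\ge2$. Hence $|Dh|_{(0)}$ is bounded by $r^{-1}$, respectively $r^{-3/2}$, times the $L^2$ norm of $Dh$ on $GB_y$.

For undifferentiated quantities, let $\bar H(r)$ be the root mean square of $H$ on an orbit. For any weight $w(r)>0$,
$$\bar H(r_1)\le\bar H(r_2)+C\Big(\int_{r_1}^{r_2}\frac{dr}{w\varphi r^3}\Big)^{1/2}\Big(\int_{r_1\le r\le r_2}w|\nabla H|^2dV\Big)^{1/2}.\tag{5.2}$$
Take $w=1$, average over $r_2\in[\frac32r_1,2r_1]$, and use $\int_{B_y}|\log\varphi|\lesssim\log t$. For $r=r(y)\le t/4$ we obtain
$$|h|_{(0)}+|Dh|_{(0)}\lesssim r^{-1}t^\kappa\,\big\||h|_1\big\|_{L^2(r/2\le r'\le3r)} .$$
On this region $W\approx t^p$. The pointwise bound follows from the energy part of $\|h\|_X$. The integrated bound follows from the $LE$ part and Cauchy–Schwarz in $t$, because $(p-\beta)/2-2\kappa>1/2$.

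For $r\ge t/4$, use (5.2) with $w=W$ and $r_2=\infty$. This gives $\mathsf h\lesssim\epsilon_1v^{-3/2+\kappa}$ and completes (b). For (c), apply (5.2) to $\nabla^i\Omega^lh$ with $w=1+W_-$ and $r_2=\infty$. ∎

### 5.2. The Source Terms

By (1.2), $|\partial_t(ab)|\lesssim a|b|^2+|f|/a$ and $|\partial_t^2(ab)|\lesssim a|b|^3+|b||f|/a+|f'|/a^2$. With (3.1), (3.2) and Lemma 4.1 this gives, on the support $\{r\le t/4\}$ of $k_0$,
$$|\nabla^jk_0|\lesssim a^2|b|^2x^{-2+\alpha}r^{-j},\qquad |\nabla^jDk_0|\lesssim a|b|\nu x^{-2+\alpha}r^{-j},\tag{5.3}$$
$$|D_T^2k_0|\lesssim\big(a^2|b|^2t^{-2}+a^{-1}\nu(|f|+|f'|)\big)x^{-2+\alpha}.$$
Note that $a^2|b|\nu\lesssim\epsilon_1/t$. We also have, with an absolute constant,
$$|\mathcal AH|\le C\nu x^{-3}|H|_1 .\tag{5.4}$$
Finally, $|K|\lesssim r^{-1}$ and $|\mathrm{Rm}|+|DK|\lesssim r^{-2}$. So $\mathcal N_0$ is a quadratic form in $(Dk,k/r)$ with bounded coefficients.

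**Lemma 5.2.** *We have $\|F\|_*\lesssim\epsilon_1^{7/5}$ and $\iint tr^{-4}|F|\lesssim\epsilon_1^{1/2}$.*

*Proof. The profile error.* The choice of $\Xi$ cancels $2S(b)$ where $\chi=1$. Moreover,
$$|\mathcal Ak_0|+|\mathcal N(k_0)|\lesssim a|b|\nu^2x^{-3}\lesssim(a|b|^3+\nu|f|/a)x^{-3}.$$
Hence $\mathcal S$ is $G$-invariant, and it and its spatial derivatives are bounded by a constant times
$$\mathbf 1_{r\le t/4}\Big[\frac{a|b|^3}{x^{3}}+\frac{a^2|b|^2}{t^2x^{2-\alpha}}+\frac{\nu(|f|+|f'|)}{ax^{2-\alpha}}\Big]+\mathbf 1_{r\ge t/8}\frac{|b|^2}{x^{4-\alpha}} .\tag{5.5}$$
The volume element is a constant times $r^3dr\,d\mathsf g$. The four terms contribute to $\|\mathcal S\|_*^2$ at most the time integrals of
$$t^{6/5}a^7|b|^6,\qquad (a^2|b|)^4t^{-8/5},\qquad t^{12/5}a^2\nu^2(|f|+|f'|)^2,\qquad (a^2|b|)^4t^{-8/5}.$$
By Lemma 4.1, $a^7|b|^6\lesssim\epsilon_1^{7/2}t^{-5/2}$ and
$$a\nu^2t^{6/5}\lesssim\big(1+(\epsilon_1t)^{1/2}\big)\nu^2t^{6/5}\lesssim\epsilon_1^{4/5}.$$
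So (4.1) gives $\|\mathcal S\|_*^2\lesssim\epsilon_1^{14/5}$. Similarly,
$$\int tr^{-4}|\mathcal S|\,dV\lesssim\epsilon_1^{1/2}t^{-3/2}+|f|+|f'| ,$$
whose time integral is $O(\epsilon_1^{1/2})$.

*The linear term.* We use $v\lesssim tx$. By (5.4),
$$\|\mathcal Ah\|_*^2\lesssim\sup_t(a^2t^{\alpha+\beta}\nu^2)\,\|h\|_{LE}^2\lesssim\epsilon_1^{14/5}.$$
Splitting at $r=t/2$ gives $\int W^{-1}v^\beta r^{-5}dV\lesssim t^{\beta-p}/a$. Therefore
$$\Big(\int xr^{-4}|h|_1dV\Big)^2\lesssim a^{-3}t^{\beta-p}\int Wv^{-\beta}r^{-1}|h|_1^2dV .\tag{5.6}$$
Since $t\nu\lesssim1$ and $p-\beta>1$, we get $\iint tr^{-4}|\mathcal Ah|\lesssim\epsilon_1$.

*The nonlinear term.* By (5.3) and Lemma 5.1(b),
$$|\mathcal N_h|\lesssim\big(\mathsf h+\epsilon_1(tx)^{-1}\mathbf 1_{r\le t}\big)\Theta\lesssim\epsilon_1r^{-1}v^{-1/2+2\kappa}\Theta .$$
Lemma 5.1(a) then gives $\|\mathcal N_h\|_*\lesssim\epsilon_1^2$.

For the second estimate, the part containing $\epsilon_1/(tx)$ is treated as in (5.6), with $\beta+2\kappa$ in place of $\beta$. The other part satisfies
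$$tr^{-4}\mathsf h\Theta\lesssim tr^{-3}\Theta^2\lesssim Wv^{-\beta-2\kappa}r^{-1}\Theta^2,$$
because $p-\beta-2\kappa>1$. ∎

### 5.3. Proof of Proposition 4.2

By (3.1), $\partial_s=aD_T+a(\nabla_V^0-A_\perp)$. Differentiate $c(h)$ twice, moving the last operator onto $Z_j$ each time. Since $LZ_j=0$, equation (3.3) yields
$$a^{-2}|z|\lesssim\int r^{-4}\big(|F|+\nu x|h|_1\big)dV .$$
We have $\int W^{-1}v^{-\alpha}r^{-9}dV\lesssim t^{-p-\alpha}a^{-5}$. So Cauchy–Schwarz, (5.6) and Lemma 5.2 give
$$\int t^{p+\alpha}a|z|^2dt\lesssim\epsilon_1^{14/5}\le\epsilon^{5/2},\qquad \int ta^{-2}|z|\,dt\lesssim\epsilon_1^{1/2}\le\epsilon^{1/3}.\tag{5.7}$$

On an $s$-interval of length $2$, both $t$ and $a$ vary by bounded factors. By (3.5),
$$(|f|+|f'|+|c|)(s)\lesssim\epsilon\mathbf 1_{s\le2}+\int_{s-2}^s|z|\,ds' .$$
With (5.7) and $dt=a\,ds$, this gives all the claimed bounds for $f$ and $c$. Also $\|a^{-2}f\cdot Z\|_*^2\lesssim\int t^{p+\alpha}a|f|^2dt$, so $\|Ph\|_*\lesssim\epsilon$.

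Finally, the part of $2f$ in (3.5) that comes from the initial values is supported in $s\le2$ and has $s$-integral $-c'(0)=\ell_0$. There $a$ and the $E_j$ are within $O(\epsilon)$ of their initial values. By (1.3), for $s\ge2$,
$$|\dot\zeta-\ell_0|\lesssim\epsilon^2+\int|z|\,dt\lesssim\epsilon^{5/4}.\qquad∎$$

## 6. Local Energy Decay

**Proposition 6.1.** *If $t_0$ is large, then*
$$\|h\|_X^2\lesssim\epsilon^2+\|Ph\|_*^2+\int t^pa|c|^2dt+\sup_tt^pa^2|c|^2+\int t^{p-2N\beta}\mathcal I^2dt .$$

About the profile, the proof uses only $\delta\le a\le t^{1/2}$, $|b|\lesssim1/t$ and $|\dot b|\lesssim1/(at)$. Deviations from flat geometry are measured by
$$\vartheta=x^{-4}r^{-1}+x^{-3}t^{-1}.$$
Checking the regions $r\le t/2$ and $r\ge t/2$ separately, one finds
$$v^\alpha r\vartheta+Wx^{-2}t^{-1}\lesssim t^{-1/4}\,Wv^{-\beta}r^{-1}.\tag{6.1}$$
All integrals below are finite by (4.2), and integration by parts is justified by radial cutoffs.

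### 6.1. Multiplier Identities

Since $\operatorname{tr}K=0$, the wave operator of $D$ is $\Box=-D_T^2+\Delta=P-2\mathring R$. Let
$$Q_{\mu\mu'}=\langle D_\mu H,D_{\mu'}H\rangle-\tfrac12\bar g_{\mu\mu'}\langle D^\lambda H,D_\lambda H\rangle .$$
For a vector field $Y$ and a function $\varrho$, the current
$$J^{Y,\varrho}_\mu=Q_{\mu\lambda}Y^\lambda+\varrho\langle H,D_\mu H\rangle-\tfrac12(\partial_\mu\varrho)|H|^2$$
satisfies
$$\begin{aligned}\operatorname{div}J^{Y,\varrho}={}&\langle\Box H,D_YH+\varrho H\rangle+\bar\nabla^\mu Y^\lambda\langle D_\mu H,D_\lambda H\rangle+(\varrho-\tfrac12\operatorname{div}Y)\langle D^\lambda H,D_\lambda H\rangle\\&-\tfrac12(\Box\varrho)|H|^2+O\big(|\mathcal F(Y,\cdot)||H||DH|\big),\end{aligned}\tag{6.2}$$
where $\mathcal F$ is the curvature of $D$. In particular, the energy current $J^E=J^{T,0}+\langle\mathring RH,H\rangle T$ satisfies, with absolute constants,
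$$dt(J^E)=-\tfrac12|DH|^2+\langle\mathring RH,H\rangle,\qquad \operatorname{div}J^E=\langle PH,D_TH\rangle+O(|b|x^{-4}|H|_1^2).\tag{6.3}$$

Put $\mu=x^{-2}+r^{-\beta}$. For $\lambda=1$ or $\lambda=t^{-\beta}$ define
$$\mathfrak m_\lambda[H]=r^{-1}\mu\big((\varphi+\lambda)|DH|^2+|D_nH|^2\big)+r^{-3}|H|^2 .$$

**Lemma 6.2.** *There are a constant $R$ and a current $J^M=J^{Y,\varrho}$, with $Y$ a bounded multiple of $\nabla r$ and $|\bar\nabla Y|+|\varrho|+r|D\varrho|\lesssim r^{-1}$, such that*
$$\operatorname{div}J^M\ge\langle PH,D_YH+\varrho H\rangle+C^{-1}\mathfrak m_\lambda[H]-Ca^{-3}\big(\mathbf 1_{x\le R}|H|^2+\lambda\mathbf 1_{x\le2}|\Omega H|^2\big).$$

*Proof.* Let $\chi_1(x)$ equal $1$ for $x\le3/2$ and $0$ for $x\ge2$. With a small constant $\theta_0$, take
$$Y=\big(3-x^{-2}-(\delta/r)^\beta\big)\nabla r,\qquad \varrho=\tfrac12\operatorname{div}Y-\theta_0\varrho_1,\qquad \varrho_1=r^{-1}\mu(\varphi+\lambda\chi_1).$$
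By (1.1), $\nabla^2r=r^{-1}\operatorname{diag}(2x^{-4},\varphi,\varphi,1+x^{-4})$. Hence the spatial derivative of $Y$ satisfies
$$\nabla Y\gtrsim r^{-1}\operatorname{diag}(\mu,\varphi,\varphi,1).$$

The third term of (6.2) is $\theta_0\varrho_1(|D_TH|^2-|\nabla H|^2)$. For $x\le2$ the Killing fields control the two degenerate directions:
$$|\nabla_{e_1}H|+|\nabla_{e_2}H|\lesssim a^{-1}(|\Omega H|+|H|).$$
For small $\theta_0$ we therefore control all derivative terms of $\mathfrak m_\lambda$, up to the stated errors.

The remaining components of $\bar\nabla Y$ are $O(|b|x^{-2})$. This is $O(t^{-1/4}r^{-1}\mu\lambda)$, so they are absorbed.

On flat $\mathbb R^4$ one has $-\Delta\operatorname{div}(r^j\partial_r)=(1-j^2)(j+3)r^{j-3}$. Hence $-\Delta\operatorname{div}Y\ge(6-Cx^{-2})r^{-3}$. Also $|\Delta\varrho_1|\lesssim r^{-3}$, and (3.2) gives $|T^2\varrho|\lesssim(a/t)r^{-3}$. So $-\frac12\Box\varrho\ge(1-Cx^{-2})r^{-3}$.

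Finally, the terms containing $\mathcal F$ or $\mathring R$ are $O\big(x^{-3}r^{-2}|H|(\varphi^{1/2}|DH|+|H|/r)\big)$. Cauchy–Schwarz and a large choice of $R$ complete the proof. ∎

Put $D_\pm=D_T\pm D_n$ and $\psi=r^{3/2}h$. For $x\ge2$ define
$$\mathcal G=|D_+h|^2+|\nabla^\top h|^2+r^{-2}|h|^2,\qquad \mathcal G_0=|\nabla^\top\psi|^2+\tfrac34r^{-2}|\psi|^2 .$$

**Lemma 6.3.** *Let $w(t,r)\ge0$ be supported in $x\ge2$. With all integrals taken in the measure $r^{-3}dV$,*
$$\begin{aligned}&\Big[\int w(|D_+\psi|^2+\mathcal G_0)\Big]_{t_0}^{t}+\iint(-D_-w)|D_+\psi|^2+\Big(\frac{2w}r-D_+w\Big)\mathcal G_0\\&\qquad\lesssim\iint wr^{3/2}|Ph||D_+\psi|+w\vartheta r^3|h|_1^2 .\end{aligned}$$

*Proof.* Let $\Delta^\top$ be the rough Laplacian along the orbits. By (3.2) and $\operatorname{div}n=3/r+O(\vartheta)$,
$$r^{3/2}Ph=-D_-D_+\psi+\Delta^\top\psi-\tfrac34r^{-2}\psi+O(r^{3/2}\vartheta|h|_1).$$
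Multiply by $-2wD_+\psi$ and integrate by parts, first along the orbits and then along $T\pm n$. These two fields have divergence $O(\vartheta)$ in the measure $r^{-3}dV\,dt$. The flow of $T+n$ maps orbits to orbits and expands their lengths at the rate $r^{-1}+O(\vartheta)$. Since $\mathcal F=O(\vartheta/r)$, this gives
$$2\langle\nabla^\top\psi,\nabla^\top D_+\psi\rangle=D_+|\nabla^\top\psi|^2+2r^{-1}|\nabla^\top\psi|^2+O(\vartheta\mathcal G_0).$$
The zeroth order term satisfies the analogous identity, and the lemma follows. ∎

### 6.2. Proof of Proposition 6.1

Define
$$\mathcal E=\sup_t\int W|h|_1^2dV,\qquad \mathcal M=\iint W\mathfrak m_{t^{-\beta}}[h]\gtrsim\|h\|_{LE}^2,$$
$$\mathcal Y=\sup_t\int_{x\ge3}v^\alpha r^{-1}|h|^2dV+\iint_{x\ge3}v^\alpha\mathcal G,\qquad \mathcal K=\iint_{x\le R}Wa^{-3}|h|^2 .$$
Let $\mathcal R$ be the right side of the proposition plus $\|Ph\|_*\mathcal M^{1/2}+t_0^{-1/4}\mathcal M$. It suffices to show $\mathcal E+\mathcal M\lesssim\mathcal R$. Note that
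$$\iint W|Ph||h|_1\lesssim\|Ph\|_*\|h\|_{LE}\lesssim\mathcal R .$$

*Step 1: $\mathcal Y\lesssim\mathcal R$.* Apply Lemma 6.3 with
$$w=\chi_2(x)\Big(1+\int_u^\infty\langle u'\rangle^{-p}du'\Big)rv^\alpha,$$
where $\chi_2$ increases from $0$ at $x=2$ to $1$ at $x=3$. We have $D_-u\ge1/2$, $D_+u=O(r\vartheta)$ and $D_\pm r=\pm1+O(r\vartheta)$. Also $r^2\vartheta/W\lesssim t^{-1/4}$ by (6.1). Hence, up to errors $O(v^\alpha r\vartheta)$,
$$-D_-w\ge\chi_2\big(v^\alpha+\tfrac12rv^\alpha W^{-1}\big),\qquad 2w/r-D_+w\ge\tfrac12\chi_2v^\alpha .$$
The errors are covered by (6.1). The source term is at most $C\|Ph\|_*$ times the square root of the bulk term with weight $\chi_2rv^\alpha W^{-1}$. The claim follows.

*Step 2: $\mathcal E\lesssim\mathcal R$.* For $x\ge3$ the gradient of $u$ is $-(T+n)+O(r\vartheta)$. So for $J=J^E$ or $J=J^M$,
$$|J^\lambda\partial_\lambda W|\lesssim v^\alpha\big(\mathbf 1_{x\ge3}\mathcal G+r\vartheta|h|_1^2\big).\tag{6.4}$$
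The integral of the right side is $O(\mathcal R)$, by Step 1 and (6.1). Integrating $\operatorname{div}(WJ^E)$ therefore gives, at each time,
$$\int W\big(|Dh|^2-2\langle\mathring Rh,h\rangle\big)dV\lesssim\mathcal R .\tag{6.5}$$

Let $\Psi=\chi(r/t)W^{1/2}$. By (2.1) and scaling, there is $\theta_1>0$ such that
$$2\int\Psi^2\langle\mathring Rh,h\rangle dV\le(1-\theta_1)\int|\nabla(\Psi h)|^2dV+Ca^2|c(\Psi h)|^2 .$$
We need three error estimates.

- Since $|\Psi-t^{p/2}|\lesssim t^{p/2}\min(1,r/t)$, Cauchy–Schwarz gives $a^2|c(\Psi h)-t^{p/2}c(h)|^2\lesssim t^{-1/2}\mathcal E$.
- Since $|\nabla\Psi|^2\lesssim t^{p-2}\mathbf 1_{r\le t/4}$, we have $\int|\nabla\Psi|^2|h|^2\lesssim\mathcal Y+t^{-1}\mathcal E$.
- On $r\ge t/8$ the potential contributes $O(t^{-1}\mathcal E)$.

Thus (6.5) gives $\int W|Dh|^2\lesssim\mathcal R+t_0^{-1/2}\mathcal E$. The term $\int Wr^{-2}|h|^2$ is controlled by Hardy's inequality for $\Psi h$ on $r\le t/8$, and by $\mathcal Y$ elsewhere. This proves the claim.

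*Step 3: $\mathcal M\lesssim\mathcal K+\mathcal R$.* Integrate $\operatorname{div}(WJ^M)$ with $\lambda=t^{-\beta}$, and use (6.4) and Step 2. Only the term containing $\Omega h$ remains. On each orbit, interpolation gives, for any $\theta>0$,
$$t^{-\beta}\|\Omega h\|^2\le\theta\|h\|^2+C_\theta t^{-2N\beta}\|\Omega^{2N}h\|^2 .$$
The first term is absorbed by $\mathcal M$. By Hardy's inequality the second contributes $O(\int t^{p-2N\beta}\mathcal I^2dt)$.

*Step 4: the outgoing condition.* We claim that for $R'\ge3$, and $t_0$ large depending on $R'$,
$$\iint_{3\le x\le R'}Wa^{-1}\mathcal G\le C\mathcal M+C_{R'}\mathcal R,\tag{6.6}$$
with $C$ independent of $R'$.

Use Lemma 6.3 with $w=W\rho(x)$. Here $\rho$ is nondecreasing, vanishes for $x\le2$, equals $x$ on $[3,R']$, is concave for $x\ge3$, and is constant for $x\ge2R'$. For $x\ge3$, up to errors $O_{R'}(v^\alpha)$,
$$-D_-w\ge\frac{W\rho'}{2a},\qquad \frac{2w}r-D_+w\ge\frac{W\rho}{r}.$$
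These errors are controlled by $\mathcal Y$. Moreover $w\vartheta\lesssim W(x^{-3}r^{-1}+x^{-2}t^{-1})$ uniformly in $R'$. So this term and the region $2\le x\le3$ contribute $O(\mathcal M)$, which proves (6.6).

*Step 5: removal of $\mathcal K$.* Regard $H=t^{p/2}ah$ as a section over $\mathbb R_s\times(M,g_0)$. Then $\mathcal K\approx\|H\|^2_{L^2(x\le R)}$. By (3.1), on $x\le R'$,
$$\partial_sH=t^{p/2}a^2D_Th+O_{R'}(t^{-1/2})\big(\varphi^{1/2}|\nabla^0H|+|H|\big),$$
$$(\partial_s^2+L)H=-t^{p/2}a^3Ph+\mathcal DH .$$
Here $\mathcal D$ is a second order operator in $s$ and the space variables. When it is written with all derivatives on the left, its coefficients are $O_{R'}(t^{-1/2})$, because $|ab|+|\partial_s(ab)|\lesssim a/t$.

Multiply $H$ by a cutoff in $s$ which vanishes near the endpoints and equals $1$ at distance at least $1$ from them. All terms created or lost in this way are bounded by $C\sup_s\|H\|^2_{L^2(x\le R')}\le C_{R'}\mathcal E$. Take the Fourier transform in $s$, apply Lemma 2.2, and integrate in $\tau$. The resulting terms are estimated as follows.

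- The first two integrals in $B_{\tau,R'}$ contribute at most $C(\mathcal M+\mathcal Y)+C_{R'}\mathcal R$. For $r\ge t/2$ we use $t^pr^{-3}\lesssim v^\alpha r^{-2}$.
- The third integral is bounded by (6.6).
- The negative Sobolev norm absorbs the derivatives in $\mathcal D$. So $\mathcal DH$ contributes $C_{R'}t_0^{-1}\mathcal M$.
- The source contributes $\iint_{x\le R'}t^pa|Ph|^2\lesssim\|Ph\|_*^2$.
- The last term contributes $\int t^pa|c|^2dt$.

Altogether $\mathcal K\le C\theta\mathcal M+C_\theta\mathcal R$, with $C$ independent of $\theta$. Choose $\theta$ small, which fixes $R'$, and then $t_0$ large. Step 3 now gives $\mathcal M\lesssim\mathcal R$. ∎

## 7. Top Order Energy Estimate

In this section we prove Proposition 4.3. Norms are in $L^2(dV)$.

### 7.1. The Energies

Let $\mathcal C=\sum\Omega^2$ be the Casimir operator. For $j+l\le N$ put
$$H_{jl}=L_t^j\mathcal C^lh,\qquad \mathcal E_{jl}=\|D_TH_{jl}\|^2+\langle L_tH_{jl},H_{jl}\rangle\ge0 .$$
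Define
$$\mathbf E=\epsilon^2+\sum_{j+l\le N}\mathcal E_{jl}+\sum_{i+l\le2N}\int W_-|D\nabla^i\Omega^lh|^2dV .$$
We claim that $\mathbf E\approx\epsilon^2+\mathcal I^2$. The upper bound follows from Hardy's inequality.

For the lower bound, (2.1) gives, with an absolute constant,
$$\big\||H_{0l}|_1\big\|^2\le C\big(\mathcal E_{0l}+a^2|c(H_{0l})|^2\big).\tag{7.1}$$
The last term vanishes for $l\ge1$ by invariance of the $Z_j$. For $l=0$ it is $O(\epsilon^2)$ by Proposition 4.2. Since $L\ge0$, we also have $\|H_{jl}\|^4\le\mathcal E_{j-1,l}\mathcal E_{jl}$ for $j\geq1$. The slices have bounded geometry, so elliptic regularity controls all pure spatial derivatives. Mixed derivatives follow by interpolation on each isotypic component. Commuting $D_T$ past spatial derivatives costs $O(\mathcal I/t)$, which is absorbed.

Call a quantity *acceptable* if it is bounded by
$$\Lambda(t)\mathbf E+C\epsilon t^2\mathbf E^{1/2},\qquad\text{where}\quad\int_{t_0}^t\Lambda\le C+C\epsilon_1\log t .$$
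By Lemmas 4.1 and 5.1, $\Lambda$ may include $\nu/a$, $|f|$, $t^{-3/2}$, $\epsilon_1/t$ and $\sup_M\mathsf h$.

### 7.2. Source Terms and Nonlinear Terms

Let $\Gamma$ be one of the operators $L_t^j\mathcal C^l$ or $\nabla^i\Omega^l$ above. By (5.5) and Proposition 4.2,
$$\big\|(1+W_-)^{1/2}\,\Gamma(\mathcal S-2a^{-2}f\cdot Z)\big\|\lesssim\epsilon t^2 .$$

Write $\Gamma\mathcal N_h=q^{i\mu}(k)\nabla_iD_\mu\Gamma h+\mathcal R_\Gamma$. The Moser product and commutator inequalities on $G\times B_y$, together with (5.3), give
$$|\mathcal R_\Gamma|_{(0)}\lesssim\mathsf h|Dh|_{(2N)}+\Theta|h|_{(2N)}+\frac{\epsilon_1}t\mathbf 1_{r\le t/2}\big(|Dh|_{(2N)}+r^{-1}|h|_{(2N)}\big).$$
The first and third terms have weighted norm at most $\Lambda\mathcal I$. For the second, Lemma 5.1(c) and $\langle u_+\rangle(1+W_-)\lesssim W$ give
$$\big\|(1+W_-)^{1/2}\Theta|h|_{(2N)}\big\|\lesssim\Big(t^{2\kappa-\frac{p-\beta}2}\big\|(Wv^{-\beta-2\kappa}r^{-1})^{1/2}\Theta\big\|+t^{\kappa-\frac32}\big\|W^{1/2}v^{-\kappa}\Theta\big\|\Big)\mathcal I .$$
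The bracket is integrable in time by Lemma 5.1(a).

The principal term is integrated by parts. Suppose $|Y'|\lesssim1$, $|\varrho'|\lesssim1/r$ and $|\bar\nabla Y'|+|\varrho'|+r|D\varrho'|\lesssim1/t$. Since $q$ acts as a scalar,
$$\langle q^{i\mu}\nabla_iD_\mu H,D_{Y'}H+\varrho'H\rangle=\operatorname{div}J'+O\big((|Dq|+|q|/t)|H|_1^2\big),\qquad |J'|\lesssim|q||H|_1^2 .\tag{7.2}$$
Here $|q|+|Dq|\lesssim\mathsf h+\epsilon_1/t$. So the bulk error is acceptable, and $J'$ changes the energy by $O(\epsilon_1\mathbf E)$.

### 7.3. Linear Terms

*The exterior energy.* Use the current $W_-J^{T,0}$ for $H=\nabla^i\Omega^lh$. On its support $r\ge t-1$, so $x\gtrsim r/t^{1/2}$ and $r\vartheta\lesssim t^{-2}$. The derivative of $W_-$ produces a term of favorable sign, up to $O\big((r\vartheta+|q|)(1+W_-)|DH|^2\big)$.

Every linear lower order term and every commutator contains $K$, $\mathrm{Rm}$ or one of their derivatives. After writing $h=r\cdot(h/r)$, their coefficients are $O(x^{-3}/t)$. Since $W^{1/2}x^{-3}/t\lesssim t^{-3/2}$ here, they are acceptable by Hardy's inequality.

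*The case $j=0$.* The operator $\mathcal C$ commutes with $P$ and $\mathcal A$. By (6.3), (5.4) and (7.1), the linear terms contribute at most $C_0|b|\mathcal E_{0l}$, plus acceptable terms, to $\partial_t\mathcal E_{0l}$. The constant $C_0$ is absolute. In particular it does not depend on $l$, $N$ or $\delta$.

*The case $j\ge1$.* Let $H=H_{jl}$. We have
$$[D_T,L_t]=K*\nabla^2+\nabla K*\nabla+(\nabla^2K+D_T\mathrm{Rm})*{}.$$
Each further derivative on $K$, and each factor of $\mathrm{Rm}$ or $K$, gains a factor $1/a$, provided $|b|$ is replaced by $\nu$. Hence the linear terms in $PH$ are
$$K*\nabla^{2j}D\mathcal C^lh+O_{L^2}(\nu\mathcal I/a).$$
Integration by parts with the weight $x^{-4}$, whose logarithmic derivative is $O(1/a)$, gives
$$\int x^{-4}|\nabla^{2j}D\mathcal C^lh|^2dV\lesssim\int x^{-4}|DH|^2dV+a^{-1}\mathcal I^2 .$$
By (6.3), the only contribution to $\partial_t\mathcal E_{jl}$ which is not acceptable is therefore bounded by
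$$C_2|b|\int x^{-4}|DH|^2dV ,\tag{7.3}$$
where $C_2$ depends on $N$.

To remove (7.3), take $J^M$ from Lemma 6.2 with $\lambda=1$ and replace $\mathcal E_{jl}$ by
$$\mathcal E_{jl}-m(t)\int dt(J^M[H])\,dV,\qquad m=C_3\,a\,(|b|^2+t^{-4})^{1/2}.$$
Since $m\,\mathfrak m_1[H]\ge C_3|b|x^{-3}|DH|^2$, the Morawetz bulk term dominates (7.3) when $C_3$ is large. The new errors are acceptable for the following reasons.

- Since $j\ge1$, we have $\|H\|+\|\Omega H\|\lesssim\mathcal I$. These terms carry the coefficient $ma^{-3}\lesssim\nu/a+t^{-2}$.
- We have $|\dot m|\lesssim t^{-3/2}+|f|/a$.
- The linear terms in $PH$ have norm $O(\nu\mathcal I)$, and $m\nu\lesssim t^{-3/2}$.
- The multiplier $(mY,m\varrho)$ satisfies the hypotheses of (7.2), so Section 7.2 applies to the remaining terms.

The correction itself is $O(t^{-1/2}\mathbf E)$.

### 7.4. Proof of Proposition 4.3

Adding all these identities, we obtain a modified energy $\tilde{\mathbf E}\in[\mathbf E/2,2\mathbf E]$ with
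$$\partial_t\tilde{\mathbf E}\le(2C_0|b|+\Lambda)\tilde{\mathbf E}+C\epsilon t^2\tilde{\mathbf E}^{1/2}.$$
By Lemma 4.1 and Gronwall's inequality, $\mathcal I(t)\lesssim\epsilon t^{C_1}$ with the absolute constant $C_1=C_0+4$.

Our choice of $N$ then gives $\int t^{p-2N\beta}\mathcal I^2dt\lesssim\epsilon^2$. Propositions 6.1 and 4.2 yield $\|h\|_X\lesssim\epsilon$. ∎
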